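\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\cB}{{\mathcal B}}
\DeclareMathOperator{\re}{Re}
\newcommand{\heading}[1]{\bigskip\noindent{\it #1}}

\begin{document}
\title{Loop groups and holomorphic discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper gives an elementary proof of the stability theorem of Hurtubise and
Murray for rational curves in the flag manifolds of a loop group, with a better
range: the inclusion of the based holomorphic maps of multi-degree $(k_i)$ into
the based continuous maps is $\min(k_i)$-connected. Spheres are replaced by
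discs, which are then deformed using the $SL(2,\CC)$ subgroups attached to the
simple roots. The argument works directly with homotopy groups.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Framed $G$-bundles on $\PP^1\times\PP^1$, and with them instantons on the
four-sphere, can be described as rational curves in a homogeneous space of the
loop group $LG$ \cite{A,Do1}. The conjecture of Atiyah and Jones \cite{AJ} then
becomes an analogue of Segal's theorem on rational functions \cite{Se}. It was
proven for the classical groups in \cite{BHMM2,Ki,Ti1,Ti2}. Hurtubise and Murray
\cite{HM} treated all groups and all flag manifolds $X=LG/P$. Their theorem says
that the inclusion
$$Hol^*_{\bk}(\PP^1,X)\longrightarrow \Omega^2_{\bk}X$$
of based holomorphic maps into based continuous maps is an isomorphism on $H_j$
for $j\le[\min(1/2,c)\,\ell(\bk)]-1$, and on $\pi_j$ for
$j\le[\min(1/2,c)\,\ell(\bk)]-s-2$. Here $\ell(\bk)$ is the smallest entry of
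the multi-degree $\bk$, $c$ is a positive constant depending on $X$, and $s$ is
the rank of $\pi_3(X)$. We obtain both isomorphisms for all $j<\ell(\bk)$
(Theorem \ref{main}).

The proof in \cite{HM}, the only one we know of in this generality, follows
\cite{BHMM1,BHMM2,BHM}. It describes maps as configurations of principal parts,
bounds the codimensions of strata by resolving singularities, and feeds
homological stability for labelled configurations into a spectral sequence.
Gravesen's theorem \cite{Gr} identifies the limit, and the passage to homotopy
needs the study of Abelian covers in \cite{BHM}. None of these results is used
here. Apart from general facts of analysis and topology, we need only the basic
structure of loop groups, recalled in Section 2.

The plan is as follows. In Section 3 we replace spheres by discs with boundary in
the big cell. A disc can be multiplied by a holomorphic matrix in one of the
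$SL(2,\CC)$ subgroups of $LG$, and this is how we raise the degree. Section 4
shows that a family of at most $\ell(\bk)$ parameters which can be made
holomorphic after such a multiplication could already be made holomorphic before
it. Section 5 shows, by approximating functions on the circle by Laurent
polynomials, that finitely many multiplications always suffice.

Several of the ideas have precedents. The discs are a version of Gravesen's
principal parts \cite{Gr} in which no quotient is taken. Counting jets to show
that most poles are simple comes from \cite{BHMM1}; our count uses the
triangular form of Bott--Samelson coordinates, as exploited by Knutson
\cite{Kn}. Our stabilisation is a step of the Euclidean algorithm. It was
suggested by the theorem of Kamnitzer, Pham and Weekes \cite[Theorem 1.2]{KPW},
which in finite type splits off one pole wherever a sum of residues is non-zero.
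The use of Runge approximation to obtain results in the limit of large degree
goes back to Donaldson \cite{Do2}; see also \cite{Mo,Go}. Beraldo \cite{Be} has
recently proven such a limit theorem for rationally connected projective
varieties, by grafting spheres and solving a $\bar\partial$-equation. That
theorem, like the one for $G/P$ in \cite{CJS}, concerns finite dimensional
targets and gives no range.

\section{Flag manifolds of a loop group, and rank one subgroups}

\noindent{\it i) Birkhoff and Borel--Weil.}
Let $G$ be a simple, simply connected complex group, with opposite Borel
subgroups $B_G, B_G^-$, and let $N_G^-$ be the unipotent radical of $B_G^-$. Let
$LG$ be the group of smooth maps from the circle $|z|=1$ to $G$; it is
connected. Write $L^+G$, $L^-G$ for the loops which extend holomorphically to
$|z|<1$, $|z|>1$ (including $\infty$), and set
\begin{align*}
B&=\{g\in L^+G: g(0)\in B_G\},& B^-&=\{g\in L^-G: g(\infty)\in B^-_G\},\\
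L_1^-G&=\{g\in L^-G: g(\infty)=1\},& N^-&=\{g\in L^-G: g(\infty)\in N^-_G\}.
\end{align*}
Each node $j$ of the extended Dynkin diagram gives a subgroup
$G_j=SL(2,\CC)$ of Laurent polynomial loops, meeting $B^-$ in the lower
triangular matrices. Let $\Gamma$ be the group generated by the $G_j$; it
contains $G$.

Fix a non-empty set $S$ of nodes. The corresponding parabolic subgroup is
$P=P_0B$, where $P_0$ is generated by the $G_j$ with $j\notin S$. This covers
both the standard and the exotic parabolics of \cite{HM}. Let $X=LG/P$, with
base point $o$ and big cell $\Sigma=N^-o$.

We use the following standard facts. See \cite[Chapters 5, 8, 11]{PS}, where the
case of $LG/B$ is written out; $X$ is the base of a fibration of $LG/B$ by
finite dimensional flag manifolds. General parabolics are treated algebraically
in \cite{Ku}.

\begin{itemize}
\item[(F1)] Multiplication $L^+G\times L_1^-G\to LG$ is biholomorphic onto an
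open set.
\item[(F2)] $LG\to X$ is a locally trivial holomorphic bundle, $\Sigma$ is open,
and there is a holomorphic map $u:\Sigma\to N^-$ with $u(y)o=y$ and $u(o)=1$.
\item[(F3)] $P_j^-=B^-G_j=G_jB^-$ is a group. Thus $B^-\backslash P_j^-=\PP^1$,
the coset of $g\in G_j$ being its first row $[1:0]g$. Every root subgroup
$\exp(\CC z^ne_\alpha)$, with $e_\alpha$ a root vector of $G$, is conjugate
under $\Gamma$ to a subgroup of some $G_j$.
\item[(F4)] For $i\in S$, the $i$-th fundamental weight defines a holomorphic
line bundle $L_i$ on $X$, homogeneous under a central extension of $LG$, with a
holomorphic section $q_i$ on which $B^-$ acts through this weight. The set where
none of the $q_i$ vanishes is $\Sigma$. The components $\Omega^2_\bk X$ of
$\Omega^2X$ are labelled by the degrees $k_i=c_1(f^*L_i)$, $i\in S$.
\end{itemize}

Regard sections of $L_i$ as functions on the complement $\tilde X_i$ of the zero
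section in $L_i^*$. Each $G_j$ acts on $\tilde X_i$, being simply connected. The
weight condition says that $q_i(\beta y)=\beta_{11}^{\delta_{ij}}q_i(y)$ for
lower triangular $\beta\in G_j$. Hence $q_i(gy)$, for $g\in G_j$, is a
holomorphic function of the first row of $g$, homogeneous of degree
$\delta_{ij}$. For $j\ne i$ it is therefore constant. For $j=i$ it is
$g_{11}q_i(y)+g_{12}p_i(y)$, for a second section $p_i$. Applying this to a
product of two matrices gives
\begin{equation}\label{law}
q_i(gy)=q_i(y)\quad (g\in G_j,\ j\neq i),\qquad
\begin{bmatrix}q_i(gy)\\p_i(gy)\end{bmatrix}
=g\begin{bmatrix}q_i(y)\\p_i(y)\end{bmatrix}\quad(g\in G_i).
\end{equation}

\heading{ii) Generation by the $G_j$.}

\begin{lemma}\label{generation}
Let $Y$ be a compact metric space, $A\subset Y$ a closed set, and
$c:(Y,A)\to(LG,1)$ a map which is homotopic to $1$ relative to $A$. Then $c$ is
a uniform limit of finite products of maps $(Y,A)\to(G_j,1)$, with varying $j$.
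In particular, $\Gamma$ is dense in $LG$.
\end{lemma}

\begin{proof}
Subdividing the homotopy, we can suppose that $c$ is close to $1$. Fix a root
vector $e_\alpha$. The adjoint representation is irreducible, so it has a basis
of vectors $\mathrm{Ad}(g_l)e_\alpha$, $g_l\in G$. In the corresponding
coordinates near $1\in G$,
$$c(y)(z)=\prod_l g_l\exp\big(\phi_l(y,z)e_\alpha\big)g_l^{-1},$$
with $\phi_l=0$ over $A$. Truncate the Fourier series of the $\phi_l$ in $z$,
and approximate the coefficients by functions vanishing near $A$. By (F3), this
approximates $c$ by a product of maps $gc'g^{-1}$, where $g\in\Gamma$, and
$c':Y\to G_j$ equals $1$ near $A$. Write $g$ as a product of elements of the
various $G_j$. As these groups are path connected, each factor can be replaced
by a map from $Y$ into the same group, equal to $1$ on $A$ and to that factor on
the support of $c'$. This does not change $gc'g^{-1}$.
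\end{proof}

\heading{iii) Scaling.}
We also need the usual contraction of the big cell.

\begin{lemma}\label{scaling}
There are continuous families of holomorphic maps $\lambda_t:N^-\to N^-$,
$0\le t\le1$, and $\lambda_t:X\to X$, $0<t\le 1$, with $\lambda_1$ the identity,
$\lambda_t(1)=1$, $\lambda_0(N^-)=1$, and $\lambda_t(no)=\lambda_t(n)o$. In
particular, $\Sigma$ contracts to $o$.
\end{lemma}

\begin{proof}
View $G$ as a matrix group. Let $\Lambda$ be the group of loops extending
meromorphically to $|z|>1$, with a pole at most at $\infty$. Choose a
cocharacter $\mu$ of $B_G\cap B_G^-$ such that conjugation by $\mu(t)$ contracts
$N_G^-$ to $1$ as $t\to0$. Define endomorphisms of $\Lambda$ by
$$\lambda_t(g)(z)=\mu(t)\,g(z/t^\kappa)\,\mu(t)^{-1}.$$
For $n\in N^-$ one has $n(z/t^\kappa)=n(\infty)+O(t^\kappa)$. So, for a large
integer $\kappa$, the family extends continuously on $N^-$ by $\lambda_0=1$.

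As $\Gamma$ is dense, the open sets $g\Sigma$, $g\in\Gamma$, cover $X$. Hence
$\Lambda$ is transitive on $X$. The stabiliser of $o$ is $P_0(\Lambda\cap B)$,
and $\Lambda\cap B$ consists of the polynomial loops with $g(0)\in B_G$. Both
factors are preserved by $\lambda_t$, which therefore descends to $X$. The
formula $\lambda_t(gy)=\lambda_t(g)\lambda_t(u(y))o$, $y\in\Sigma$, shows that
the result is holomorphic, and continuous in all variables.
\end{proof}

\section{Spheres and discs}

\noindent{\it i) Restriction to a disc.}
Let $x$ be the coordinate on the source $\PP^1$, based at $\infty$. Let $D$ be
the disc $|x|\le1$, with boundary $S^1$. A map on $D$ is called holomorphic if
it is continuous, and holomorphic in the interior. Mapping spaces have the
compact-open topology, and $I=[0,1]$.

A map $f:D\to X$ with $f(S^1)\subset\Sigma$ has a multi-degree $\bk$: lift $f$
to $\tilde X_i$, and let $k_i$ be the winding number of $q_i(f)$ on $S^1$. Let
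$C_\bk$ be the space of these maps, and $M_\bk$ the subspace of holomorphic
ones. For $f\in M_\bk$, the section $q_i(f)$ has exactly $k_i$ zeroes.

Let $C'_\bk\subset\Omega^2_\bk X$ and $M'_\bk\subset Hol^*_\bk(\PP^1,X)$ consist
of the maps sending $|x|\ge1$ into $\Sigma$. Inclusion and restriction give a
commutative diagram
\begin{equation}\label{diagram}
\begin{matrix}
Hol^*_\bk(\PP^1,X)&\longleftarrow&M'_\bk&\longrightarrow&M_\bk\\
\downarrow&&\downarrow&&\downarrow\\
\Omega^2_\bk X&\longleftarrow&C'_\bk&\longrightarrow&C_\bk.
\end{matrix}
\end{equation}

\begin{proposition}\label{discs}
The horizontal maps in \eqref{diagram} are weak equivalences.
\end{proposition}

\begin{proof}
The homotopy $f(\rho x)$, $\rho\ge1$, preserves the primed spaces and moves any
compact family of based spheres into them. This deals with the maps on the left.
The map $C'_\bk\to C_\bk$ is a fibration, whose fibres are contractible because
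$\Sigma$ is.

For the last map, take a family $f_s\in M_\bk$, $s\in I^d$, with a lift to
$M'_\bk$ over $\partial I^d$. We must deform these data so that the lift
extends. Replacing $f_s(x)$ by $f_s(\rho x)$, with $\rho$ slightly less than
$1$, we can suppose that all the $f_s$ map a fixed annulus around $S^1$
holomorphically into $\Sigma$. Now apply $\lambda_t$, with $t$ decreasing to a
small value. On the annulus the new family is $n_s(x)o$, where
$n_s=\lambda_t(u(f_s))$; we call it $f_s$ again. The loops
$x\mapsto n_s(x)(z)\in G$ are then $C^\infty$-close to $1$, uniformly in $s$ and
in $|z|\ge1$. By (F1), applied in the variable $x$, they factor uniquely as
$$n_s=n_s^+n_s^-,$$
with $n_s^+$ holomorphic on $D$, and $n_s^-$ holomorphic on $|x|\ge1$ and equal
to $1$ at $x=\infty$. The factors are continuous in $s$, smooth in $z$, and
holomorphic for $|z|>1$. At $z=\infty$ they lie in $N_G^-$, since a loop in a
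unipotent group factors within that group (split Fourier series along a central
series). Thus $n_s^\pm(x)\in N^-$.

The maps $(n_s^+)^{-1}f_s$ on $D$ and $n_s^-o$ on $|x|\ge1$ agree on $S^1$, and
so form an element of $M'_\bk$. For $s\in\partial I^d$, uniqueness gives
$n_s^+=1$, and this element is the given lift. Finally,
$\lambda_t(n_s^+)^{-1}f_s$, $0\le t\le1$, is a homotopy in $M_\bk$ from $f_s$ to
$(n_s^+)^{-1}f_s$, constant over $\partial I^d$.
\end{proof}

By a {\it relative family} we mean a map
$f:(I^d,\partial I^d)\to(C_\bk,M_\bk)$, $d\ge0$. It is {\it compressible} if it
is homotopic as a map of pairs, or equivalently relative to $\partial I^d$, to a
map into $M_\bk$. Our aim is to show that this always holds when
$d\le\ell(\bk)=\min_{i\in S}k_i$.

\heading{ii) The action of $G_i$ on discs.}
Fix $i\in S$, write $q=q_i$, $p=p_i$, and set
$$r_f=p(f)/q(f).$$
For $f\in C_\bk$ this is a continuous function near $S^1$. For $f\in M_\bk$ it
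is meromorphic in the disc. By \eqref{law}, multiplying $f$ by a map $D\to G_i$
changes $r_f$ by a M\"obius transformation, and leaves the other $q_j(f)$ alone.
We use two kinds of matrix.

First, for continuous functions $h,g$ on $D$,
\begin{equation}\label{affine}
\begin{bmatrix}1&0\\g&1\end{bmatrix}
\begin{bmatrix}e^{-h/2}&0\\0&e^{h/2}\end{bmatrix}
\quad\text{acts by}\quad r\mapsto e^hr+g.
\end{equation}
This preserves $C_\bk$, and also $M_\bk$ if $h,g$ are holomorphic. It is joined
to the identity by the path $(th,tg)$. We write $\tau_\epsilon$ for the constant
matrix $\mathrm{diag}(\epsilon^{-1/2},\epsilon^{1/2})$, which gives
$r\mapsto\epsilon r$. Secondly,
\begin{equation}\label{euclid}
E(t)=\begin{bmatrix}t&-1\\1&0\end{bmatrix}
\quad\text{acts by}\quad (q,p)\mapsto(tq-p,\,q),\qquad r\mapsto\frac1{t-r}.
\end{equation}
We write $E_j(t)$ for the same matrix in $G_j$. Since $E(0)^4=1$ and
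$E(t)E(0)^3=\left[\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right]$, every
element of $\Gamma$ has the form
\begin{equation}\label{word}
{\mathbf E}(t)=E_{j_1}(t_1)\cdots E_{j_n}(t_n),\qquad t\in\CC^n,
\end{equation}
and one can arrange that $j_1=i$.

\section{Poles, residues, and stabilisation}

We keep $i\in S$ fixed, and set $k=k_i$. Call $f\in M_\bk$ {\it good} if $q(f)$
has a simple zero at which the residue of $r_f$ is not real. This is an open
condition. We first show that it fails only in real codimension $k$.

\heading{i) Multiplicities and codimensions.}
Fix a word as in \eqref{word}, and a holomorphic germ $y(x)$ in $X$ at $x=a$,
with $q(y(a))\ne0$. For a holomorphic germ $t(x)$ in $\CC^n$, put
$F(x)={\mathbf E}(t(x))y(x)$.

\begin{lemma}\label{jets}
As conditions on the jet of $t$ at $a$:
\begin{itemize}
\item[(a)] vanishing of $q(F)$ to order at least $m$ has complex codimension at
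least $m$;
\item[(b)] vanishing of both $q(F)$ and $p(F)$ has complex codimension at least
$2$;
\item[(c)] if $j_1=i$, having a simple zero of $q(F)$ at which $r_F$ has real
residue has real codimension at least $3$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove (a) and (b) by induction on $n$; for $n=0$ there is no vanishing. Write
$F=E_{j_1}(t_1)F_1$, where $F_1$ involves only $t_2,\dots,t_n$.

(a) If $j_1\ne i$, then $q(F)=q(F_1)$. If $j_1=i$, then
$q(F)=t_1q(F_1)-p(F_1)$. The locus where $q(F_1)$ has order at least $m$ already
has codimension at least $m$. The locus where it has order $e<m$ has codimension
at least $e$, and there the condition is a system of affine equations of rank
$m-e$ on the jet of $t_1$.

(b) The closed set $W=\{q=p=0\}$ consists of the points on whose $G_i$-orbit $q$
vanishes. As $G_iB^-=B^-G_i$, it is invariant under $B^-$. Consider the values
$t_1\in\CC$ for which $E_{j_1}(t_1)F_1(a)\in W$. By \eqref{law} there are none
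unless $q(F_1(a))=0$, which has codimension at least one by (a). They form a
discrete set or all of $\CC$. In the latter case $F_1(a)\in W$, because
$(B^-\cap G_{j_1})E_{j_1}(\CC)$ is dense in $G_{j_1}$; by induction this has
codimension at least two. Both cases give the bound.

(c) By (b) we can suppose that $p(F)=q(F_1)$ is non-zero at $a$. Then
$1/r_F=t_1-r_{F_1}$ must vanish at $a$ and have real derivative there. These are
three real conditions on the jet of $t_1$.
\end{proof}

\heading{ii) General position.}
Our families are only continuous, so we use the following form of
transversality, in the spirit of Michael's selection theorems \cite{Mi}.

\begin{lemma}\label{avoid}
Let $T$ be an open ball in a Euclidean space, and $Z\subset I^d\times T$ a
closed set. Suppose that each slice $Z_s$ is covered by countably many smooth
images of manifolds of dimension at most $\dim T-k$. If $d+e<k$, any continuous
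$\phi:I^d\times I^e\to T$ can be uniformly approximated by continuous maps
$\phi'$ with $\phi'(s,w)\notin Z_s$ for all $s,w$.
\end{lemma}

\begin{proof}
For $d=0$, make $\phi$ smooth, and translate it by a small vector outside the
null set $Z-\phi(I^e)$. For $d>0$, induction gives a solution on each slice
$s_1=\text{constant}$, and this remains a solution on nearby slices. So $I$ can
be cut into finitely many closed intervals, over each of which there is a
solution independent of $s_1$. At a point of division, join the two solutions by
a linear path. Perturb this path off $Z$ by the case $(d-1,e+1)$. If the
perturbation is small, its ends can be joined back to the two solutions by
linear paths missing $Z$. Now run through the resulting path of solutions as
$s_1$ crosses a short interval around the point of division.
\end{proof}

\begin{proposition}\label{good}
If $d<k$, any family $f:I^d\to M_\bk$ can be moved by an arbitrarily small
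homotopy to a family of good discs.
\end{proposition}

\begin{proof}
For $y\in X$, the set of $g\in LG$ with $q(g^{-1}y)\ne0$ is open and dense. So,
given $s$, Lemma \ref{generation} provides $g\in\Gamma$ such that $q(f_s)$ and
$q(g^{-1}f_s)$ have no common zero. Cut $I^d$ into small cubes, on each of which
a single $g$ has this property. Both this property and goodness survive small
perturbations, so we can treat one small cube $J$ at a time.

Write $g={\mathbf E}(c)$ with $j_1=i$, and $y_s=g^{-1}f_s$. Let $T$ be a small
ball around the constant $c$ in the space of polynomial maps $t:\CC\to\CC^n$ of
degree less than $2k$. Set
$$f_{s,t}(x)={\mathbf E}(t(x))\,y_s(x).$$
If $T$ is small enough, these discs lie in $M_\bk$, and for $s\in J$ the section
$q(y_s)$ is non-zero at the zeroes of $q(f_{s,t})$. Let $Z\subset J\times T$ be
the closed set where $f_{s,t}$ is not good.

Fix $s\in J$ and a partition $k=m_1+\dots+m_\nu$. Let $V$ be the set of
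$(a_1,\dots,a_\nu,t)$ such that $q(f_{s,t})$ has zeroes of orders $m_l$ at the
distinct points $a_l$, with real residues at the simple ones. This is a locally
closed real analytic set, hence a countable union of manifolds. For fixed
$a_1,\dots,a_\nu$, the $m_l$-jets of $t$ at the $a_l$ are independent, as
$\sum(m_l+1)\le 2k$. By Lemma \ref{jets}, the condition at $a_l$ has real
codimension at least $3$ if $m_l=1$, and at least $2m_l$ otherwise. In both
cases this is at least $m_l+2$. Therefore, in real dimensions,
$$\dim V\le 2\nu+\dim T-\sum_l(m_l+2)=\dim T-k.$$
The projections of the sets $V$ cover $Z_s$. Lemma \ref{avoid}, with $e=0$, now
gives a continuous $t:J\to T$ with $f_{s,t(s)}$ good. Extend it to $I^d$ by a
retraction onto $J$, and join it linearly to $c$.
\end{proof}

\heading{iii) Adjusting the residues.}
Let $C^+_\bk\subset C_\bk$ and $M^+_\bk\subset M_\bk$ be the open sets defined
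by
$$\re\big(x\,r_f(x)\big)>0\quad\text{for }x\in S^1.$$

\begin{proposition}\label{positive}
If $d<k$, any map $f:(I^d,\partial I^d)\to(M_\bk,M^+_\bk)$ is homotopic, as a
map of pairs, to a map into $M^+_\bk$.
\end{proposition}

\begin{proof}
By Proposition \ref{good} we can suppose that every $f_s$ is good. Write $r_s$
for $r_{f_s}$. Let $Q_s$ be the monic polynomial of degree $k$ with the same
zeroes as $q(f_s)$; it is continuous in $s$, and $Q_sr_s$ is holomorphic. Call a
pair of polynomials $(v,g)$ {\it suitable} for $s$ if
$$\re v>0\ \text{ at the roots of }Q_s,\qquad
\re\big(x(vr_s+g)\big)>0\ \text{ on }S^1.$$
This condition is convex in $(v,g)$ and open in $s$.

Every $s$ has a suitable pair. Indeed, let $a$ be a simple root of $Q_s$ at
which the residue $\rho$ is not real, and take
$$v(x)=1+c\,\frac{Q_s(x)}{(x-a)Q_s'(a)},\qquad c\text{ purely imaginary}.$$
Then $\re v=1$ at all the roots. The mean of $xvr_s$ over $S^1$ is the sum of
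the residues of $vr_s$, which is that of $r_s$ plus $c\rho$. We choose $c$ to
make its real part positive. Every real trigonometric polynomial of mean zero
has the form $\re(xg)$, so we can then choose $g$ to make $\re(x(vr_s+g))$
uniformly close to its mean.

For $s\in\partial I^d$ the pair $(1,0)$ is suitable. A partition of unity now
gives suitable pairs $(v_s,g_s)$, continuous in $s$ and equal to $(1,0)$ on
$\partial I^d$. Let $h_s$ be the polynomial of degree less than $k$ which
interpolates the principal branch of $\log v_s$ at the roots of $Q_s$, with
multiplicities. It vanishes for $s\in\partial I^d$. It is continuous in $s$, by
Hermite's formula
$$h_s(x)=\frac1{2\pi\sqrt{-1}}\oint
\frac{Q_s(\zeta)-Q_s(x)}{(\zeta-x)\,Q_s(\zeta)}\,\log v_s(\zeta)\,d\zeta,$$
the integral being over small circles around the roots. The function
$\tilde g_s=g_s+(v_s-e^{h_s})r_s$ is holomorphic on $D$, and
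$e^{h_s}r_s+\tilde g_s=v_sr_s+g_s$. The matrices \eqref{affine} for
$(th_s,t\tilde g_s)$, $0\le t\le1$, give the homotopy.
\end{proof}

\heading{iv) Stabilisation.}
Let $\delta_i$ be the multi-degree with $1$ in position $i$ and $0$ elsewhere.

\begin{proposition}\label{descent}
Let $f:(I^d,\partial I^d)\to(C_\bk,M_\bk)$ be a relative family with
$d\le k_i$. Let $b:D\to G_i$ be holomorphic, with first row $(b_1,b_2)$, and
suppose that
\begin{equation}\label{small}
|b_2\,r_{f_s}|<|b_1|\quad\text{on }S^1,\text{ for all }s.
\end{equation}
Then $bf$ is a relative family of degree $\bk+n\delta_i$, where $n\ge0$ is the
number of zeroes of $b_1$. If $bf$ is compressible, so is $f$.
\end{proposition}

\begin{proof}
The first assertion follows from $q(bf)=(b_1+b_2r_f)\,q(f)$.

Suppose first that $b=E(x)$, so that $|r_f|<1$ on $S^1$. Then
$x\,r_{bf}=1/(1-r_f/x)$ has positive real part, and $bf$ lies in
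$C^+_{\bk+\delta_i}$. By hypothesis $bf$ deforms, relative to $\partial I^d$,
into $M_{\bk+\delta_i}$. As $d<k_i+1$, Proposition \ref{positive} lets us
continue into $M^+_{\bk+\delta_i}$. The whole homotopy is a map
$I^{d+1}\to C_{\bk+\delta_i}$ sending $\partial I^{d+1}$ into the open set
$C^+_{\bk+\delta_i}$. We move all of it into that set by the operation
$r\mapsto r+R\bar x$ of \eqref{affine}, where $R\geq0$ is a continuous function
on $I^{d+1}$, zero on the boundary and large outside a small neighbourhood of
it. Now multiply by $E(x)^{-1}$. This replaces $q$ by $qr$, and $r$ has winding
number $-1$ on $S^1$. We obtain a compression of $f$ in $C_\bk$.

To reduce to this case, let $\cB_n$ be the space of holomorphic $b:D\to G_i$
such that $b_1$ has $n$ zeroes, none of them on $S^1$. We claim that $\cB_n$ is
path connected. Write $b_1=e^hQ$, with $Q$ monic of degree $n$. As $b_2$ is
non-zero at the roots of $Q$, it is congruent modulo $Q$ to $-e^{h'}$, for some
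polynomial $h'$. Multiplying by diagonal matrices on both sides, we reach the
first row $(Q,-1+gQ)$. Adding a multiple of the first column to the second, and
then of the first row to the second, we reach $E(Q)$. All of these operations
can be performed along paths in $\cB_n$, and shrinking the roots of $Q$ leads to
$E(x^n)$.

For any relative family $f$ and any $b\in\cB_n$, the family $\tau_\epsilon f$
satisfies \eqref{small} once $\epsilon$ is small, uniformly over compact sets of
$b$ and $f$. So the homotopy class of $b\tau_\epsilon f$ depends only on $n$ and
on the class $[f]$; call it $\sigma_n[f]$. If $f$ itself satisfies
\eqref{small}, all $\epsilon\le1$ are allowed, and $\sigma_n[f]=[bf]$. Taking
$b=1$ shows that $\sigma_0$ is the identity. For small $\epsilon$ the family
$E(x^n)\tau_\epsilon f$ has $|r|<2$ on $S^1$, so that
$$\sigma_1\sigma_n[f]=[E(x)\,\tau_{1/2}\,E(x^n)\,\tau_\epsilon f].$$
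The first entry of $E(x)\tau_{1/2}E(x^n)$ is $\sqrt2\,(x^{n+1}-\frac12)$, and so
$\sigma_1\sigma_n=\sigma_{n+1}$. Thus $[bf]=\sigma_1^n[f]$, and we apply the
first case $n$ times.
\end{proof}

For a node $j\notin S$ the corresponding statement is trivial. By \eqref{law},
any holomorphic $b:D\to G_j$ fixes all the $q_i$, and so acts as an automorphism
of the pair $(C_\bk,M_\bk)$.

\section{Rational approximation, and the stability theorem}

In this section we set
$$Y=I^d\times I,\qquad A=(I^d\times0)\cup(\partial I^d\times I).$$
Note that $Y$ deformation retracts onto $A$.

\heading{i) Loops in the projective line.}

\begin{lemma}\label{runge}
Let $\gamma:Y\times S^1\to\PP^1$ be continuous, and equal to $[1:0]$ over $A$.
Then $\gamma$ is a uniform limit of maps $(y,x)\mapsto[1:0]\,e_y(x)$, where
$e_y:D\to SL(2,\CC)$ is holomorphic, depends continuously on $y\in Y$, and is
independent of $y$ on $A$.
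\end{lemma}

\begin{proof}
The map $\gamma$ is homotopic to $[1:0]$ relative to $A\times S^1$. Cut the
homotopy into an even number of small steps, and replace every second map by its
antipode. This gives maps $\gamma_0=[1:0],\gamma_1,\dots,\gamma_m=\gamma$, each
constant over $A$, such that consecutive ones are nowhere equal. We approximate
the $\gamma_l$ in turn, starting with $e=1$.

Suppose that $[1:0]e$ is close enough to $\gamma_l$ to be nowhere equal to
$\gamma_{l+1}$. Then $\gamma_{l+1}e^{-1}=[\psi:1]$ for a continuous function
$\psi$ on $Y\times S^1$. Approximate $\psi$ by its Fej\'er mean of degree $n-1$
in $x$, plus $\epsilon x^{-n}$ with $\epsilon\ne0$ small. This has the form
$R_y(x)/x^n$, where $R_y$ is a polynomial with $R_y(0)=\epsilon$. Let $R^*_y$ be
the inverse of $R_y$ modulo $x^n$, of degree less than $n$, and put
$$e'_y=\begin{bmatrix}R_y&x^n\\(R_yR^*_y-1)/x^n&R^*_y\end{bmatrix}.$$
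This is a polynomial matrix of determinant one, continuous in $y$ and
independent of $y$ on $A$. The map $[1:0]e'e$ approximates $\gamma_{l+1}$.
\end{proof}

\heading{ii) Homotopy and homology groups.}

\begin{theorem}\label{main}
Let $X=LG/P$ be any flag manifold of $LG$, let $\bk=(k_i)_{i\in S}$ have
non-negative entries, and let $\ell(\bk)=\min k_i$. The inclusion
$$Hol^*_\bk(\PP^1,X)\longrightarrow\Omega^2_\bk X$$
is $\ell(\bk)$-connected. In particular, on the homotopy groups $\pi_j$, and on
the homology groups $H_j$ with any coefficients, it induces isomorphisms for
$j<\ell(\bk)$ and a surjection for $j=\ell(\bk)$.
\end{theorem}

\begin{proof}
By Proposition \ref{discs} and Whitehead's theorem, it suffices to compress
every relative family $f:(I^d,\partial I^d)\to(C_\bk,M_\bk)$ with
$d\le\ell(\bk)$.

First forget the condition on $S^1$. The spaces of all holomorphic and of all
continuous maps $D\to X$ both retract onto the constants, by shrinking the disc,
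so the inclusion of one in the other is a homotopy equivalence. Hence there is a
family $F$ of maps $D\to X$, parametrised by $Y$, such that
\begin{equation}\label{free}
F_{s,t}=f_s\ \text{ for }(s,t)\in A,\qquad F_{s,1}\text{ is holomorphic.}
\end{equation}
The map $LG\times X\to X\times X$, $(g,y)\mapsto(gy,y)$, is a fibre bundle. So
there is a map $c:Y\times S^1\to LG$, equal to $1$ over $A$, with
$c_{s,t}F_{s,t}=f_s$ on $S^1$. In particular $cF$ takes its values in the open
set $\Sigma$. Approximating $c$ by Lemma \ref{generation}, we find maps
$c_1,\dots,c_m$ with
\begin{equation}\label{factors}
c_l:(Y\times S^1,A\times S^1)\to(P^-_{j_l},B^-),\qquad
(c_m\cdots c_1F)(Y\times S^1)\subset\Sigma.
\end{equation}

We show by induction on $m$, for all $\bk$ with $\ell(\bk)\ge d$ at once, that a
relative family admitting data \eqref{free}, \eqref{factors} is compressible. If
$m=0$, then $F$ is a compression.

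Let $m>0$ and $j=j_1$. Let $\gamma$ be the image of $c_1$ in
$B^-\backslash P_j^-=\PP^1$; it equals $[1:0]$ over $A$. Approximate $\gamma$ by
$[1:0]e$ as in Lemma \ref{runge}, with $e$ taking values in $G_j$. Then
$[1:0]e=\gamma\eta$, where $\eta:Y\times S^1\to SU(2)\subset G_j$ is close to
$1$; take the shortest rotation from one point to the other. Thus
$\beta=c_1\eta e^{-1}$ takes values in $B^-$. If the approximation is close
enough, then
$$c_m\cdots c_2\,\beta\,(eF)=c_m\cdots c_2\,c_1\,\eta F$$
still sends $Y\times S^1$ into $\Sigma$.

Over $A$, the family $e$ is a single holomorphic map $b:D\to G_j$, whose first
row is projectively as close as we wish to $[1:0]$ on $S^1$. If $j\in S$, we can
therefore suppose that \eqref{small} holds, with $i=j$. By Proposition
\ref{descent}, or the remark following it if $j\notin S$, the family $bf$ is a
relative family whose degrees are at least those of $f$, and it suffices to
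compress $bf$. But $bf$ admits the data $eF$ and $c_2\beta,c_3,\dots,c_m$, with
$m-1$ factors. (If $m=1$, we simply drop $\beta$, which preserves $\Sigma$.)
This completes the induction.
\end{proof}

The theorem extends at once to reductive $G$. The component of the base point in
$X$ is then a product of flag manifolds of the above kind and of a vector space
coming from the centre. Both mapping spaces split accordingly, and for the
vector space both are contractible.

\heading{iii) Instantons and calorons.}
The applications to gauge theory follow from the same identifications of moduli
spaces as in \cite[Section 6]{HM}, which we quote without proof.

\medskip
{\it iii.1. Instantons.}
Let $K$ be the compact form of the simple group $G$, and take $P=L^+G$, so that
$X=\Omega K$. The correspondence of Atiyah and Donaldson identifies the moduli
space ${\mathcal M}_{K,k}$ of framed $K$-instantons of charge $k$ on $S^4$ with
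$Hol^*_k(\PP^1,\Omega K)$. It is written out for the classical groups in
\cite{A,Do1} and stated for all $K$ in \cite{HM}; see also \cite{JN}. Under this
identification, Theorem \ref{main} becomes:

\begin{corollary}[Atiyah--Jones conjecture]
The map ${\mathcal M}_{K,k}\to\Omega^3_kK$ induces isomorphisms on $\pi_j$ and
$H_j$ for $j<k$, and surjections for $j=k$.
\end{corollary}

{\it iii.2. Calorons.}
For $K=SU(2)$, each moduli space of framed calorons is a space
$Hol^*_\bk(\PP^1,LG/B)$ \cite{CH}, and so its map to $\Omega^2_\bk(LG/B)$ is
$\ell(\bk)$-connected. For other groups the same conclusion holds given the
corresponding identification, which is taken as a hypothesis in \cite{HM} also.

\begin{thebibliography}{BHMM2}

\bibitem[A]{A} M.F. Atiyah, {\em Instantons in two and four dimensions}, Comm.
Math. Phys. 93 (1984), 437--451.

\bibitem[AJ]{AJ} M.F. Atiyah, J.D.S. Jones, {\em Topological aspects of
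Yang--Mills theory}, Comm. Math. Phys. 61 (1978), 97--118.

\bibitem[Be]{Be} D. Beraldo, {\em Stability for holomorphic spheres in
rationally connected varieties}, arXiv:2612.51002.

\bibitem[BHM]{BHM} C.P. Boyer, J.C. Hurtubise, R.J. Milgram, {\em Stability
theorems for spaces of rational curves}, Int. J. Math. 12 (2001), 223--262.

\bibitem[BHMM1]{BHMM1} C.P. Boyer, J.C. Hurtubise, B.M. Mann, R.J. Milgram,
{\em The topology of the space of rational maps into generalized flag
manifolds}, Acta Math. 173 (1994), 61--101.

\bibitem[BHMM2]{BHMM2} C.P. Boyer, J.C. Hurtubise, B.M. Mann, R.J. Milgram,
{\em The topology of instanton moduli spaces. I: The Atiyah--Jones conjecture},
Ann. of Math. 137 (1993), 561--609.

\bibitem[CH]{CH} B. Charbonneau, J. Hurtubise, {\em Calorons, Nahm's equations
on $S^1$ and bundles over $\PP^1\times\PP^1$}, Comm. Math. Phys. 280 (2008),
315--349.

\bibitem[CJS]{CJS} R.L. Cohen, J.D.S. Jones, G.B. Segal, {\em Stability for
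holomorphic spheres and Morse theory}, arXiv:math/9904185.

\bibitem[Do1]{Do1} S.K. Donaldson, {\em Instantons and geometric invariant
theory}, Comm. Math. Phys. 93 (1984), 453--460.

\bibitem[Do2]{Do2} S.K. Donaldson, {\em The approximation of instantons}, Geom.
Funct. Anal. 3 (1993), 179--200.

\bibitem[Go]{Go} A. Gournay, {\em A Runge approximation theorem for
pseudo-holomorphic maps}, arXiv:1006.2005.

\bibitem[Gr]{Gr} J. Gravesen, {\em On the topology of spaces of holomorphic
maps}, Acta Math. 162 (1989), 247--286.

\bibitem[HM]{HM} J. Hurtubise, M. Murray, {\em Loop groups and holomorphic
bundles}, arXiv:0812.3684.

\bibitem[JN]{JN} S. Jarvis, P. Norbury, {\em Degenerating metrics and instantons
on the four-sphere}, J. Geom. Phys. 27 (1998), 79--98.

\bibitem[KPW]{KPW} J. Kamnitzer, K. Pham, A. Weekes, {\em Hamiltonian reduction
for affine Grassmannian slices and truncated shifted Yangians},
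arXiv:2009.11791.

\bibitem[Ki]{Ki} F.C. Kirwan, {\em Geometric invariant theory and the
Atiyah--Jones conjecture}, Sophus Lie Memorial Conference Proceedings,
Scandinavian University Press, Oslo, 1994.

\bibitem[Kn]{Kn} A. Knutson, {\em Frobenius splitting, point-counting, and
degeneration}, arXiv:0911.4941.

\bibitem[Ku]{Ku} S. Kumar, {\em Kac--Moody Groups, their Flag Varieties and
Representation Theory}, Progress in Mathematics 204, Birkh\"auser, 2002.

\bibitem[Mi]{Mi} E. Michael, {\em Continuous selections II}, Ann. of Math. 64
(1956), 562--580.

\bibitem[Mo]{Mo} J. Mostovoy, {\em Spaces of rational maps and the
Stone--Weierstrass theorem}, arXiv:math/0307103.

\bibitem[PS]{PS} A. Pressley, G. Segal, {\em Loop Groups}, Oxford University
Press, 1986.

\bibitem[Se]{Se} G. Segal, {\em The topology of spaces of rational functions},
Acta Math. 143 (1979), 39--72.

\bibitem[Ti1]{Ti1} Y. Tian, {\em The based $SU(n)$-instanton moduli spaces},
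Math. Ann. 298 (1994), 117--139.

\bibitem[Ti2]{Ti2} Y. Tian, {\em The Atiyah--Jones conjecture for classical
groups and Bott periodicity}, J. Diff. Geom. 44 (1996), 178--199.

\end{thebibliography}
\end{document}
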